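# Smooth realization of odometers, interval exchanges, and all systems with pure point spectrum

Claude

*Autonomous unpublished manuscript*

**Abstract.** On every compact connected manifold of dimension at least three, every aperiodic ergodic transformation with pure point spectrum is isomorphic to a volume-preserving $C^\infty$ diffeomorphism. This solves the smooth realization problem for odometers and the nonstandard realization problem for Diophantine rotations. The same holds for ergodic interval exchanges, subshifts of complexity $n^{1+o(1)}$, and a large class of rank-one transformations, including mixing ones. All the diffeomorphisms preserve a measurable Riemannian metric.

## 1. Introduction

A *system* is an invertible measure-preserving transformation $T$ of a nonatomic standard probability space $(X,\mu)$. A *smooth model* of $T$ is a measurably isomorphic $C^\infty$ diffeomorphism of a compact manifold preserving a smooth positive volume. The question of which systems have smooth models goes back to von Neumann. Finite entropy is necessary, by Kushnirenko's theorem. A recent preprint [O] shows that even zero entropy is not sufficient.

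In zero entropy, the main source of positive results is the method of Anosov and Katok [AK], which needs a circle action on the manifold.

- It realizes every Liouville circle rotation (Fayad, Saprykina and Windsor [FSW]), certain Liouville translations of tori [AK, Be], and circular systems with rapidly growing parameters (Foreman and Weiss [FW1]).
- It produces weakly mixing diffeomorphisms preserving a measurable Riemannian metric (Gunesch and Katok [GKa]). Gunesch and Kunde [GKu] obtained these for every Liouville rotation number.

Very simple systems have remained out of reach. Smooth realization of an odometer is part of Problem 7.10 of Fayad and Katok [FK]; see also [B+, §5.1]. It was not even known whether a smooth model can have an odometer factor [FW2]. It was also open whether a Diophantine circle rotation has a smooth model on any manifold other than the circle [FSW].

**Theorem A.** *Let $M$ be a compact connected smooth manifold of dimension at least $3$, possibly with boundary, and let $\nu$ be a smooth positive probability volume on $M$. Let $T$ be an ergodic system of one of the following kinds:*

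1. *a system with pure point spectrum;*
2. *an exchange of finitely many intervals, with Lebesgue measure;*
3. *a subshift having $p(n)\le n^{1+o(1)}$ words of length $n$;*
4. *a rank-one transformation whose tower heights satisfy $\log H_{n+1}/\log H_n\to1$.*

*Then $T$ is isomorphic to some $f\in\mathrm{Diff}^\infty(M,\nu)$ that preserves a measurable Riemannian metric.*

There is no arithmetic hypothesis, and $M$ need not carry a circle action. For example, every odometer and every ergodic translation of a finite- or infinite-dimensional torus has a smooth model on $S^3$.

Case 4 includes Chacon's transformation and the classical staircase transformation. The latter is mixing [Ad], and so has minimal self-joinings [Ki].

**Corollary.** *Every such $(M,\nu)$ carries a mixing $C^\infty$ diffeomorphism that has rank one, has minimal self-joinings, and preserves a measurable Riemannian metric.*

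Theorem A follows from a general criterion, Theorem B below. The method does not apply in dimension two or in the analytic category.

**Outline.** We build a divergence-free flow that performs cutting and stacking with flow tubes. Tubes representing towers of height $H$ have flux about $1/H$, while the geometry needed to connect them has complexity $H^{o(1)}$. This disparity gives smoothness, and replaces the Liouville condition. Orbits near the tube walls are too slow, so they are collected and reused at later stages.

The time-one map of this flow has $T$ as a factor. The only information lost is time modulo one. We then use this time-one map, in place of a periodic map, as the starting point of an approximation by conjugation that absorbs the extra coordinate.

The last step follows the idea of [AK]. The use of local isometries comes from [GKa, GKu], and the shears in §6 are related to the block-slide maps of [BK]. Cutting and stacking was realized by flows on open surfaces in [AOW].

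## 2. Subpolynomial rank

A *castle* of height $H$ is a finite family of disjoint towers $B_w,TB_w,\dots,T^{H-1}B_w$. Its *label function* $L$ equals $(w,i)$ on $T^iB_w$, and equals $*$ off the castle. For finite-valued functions put
$$e(L\mid L')=\min_\kappa\mu\{L\ne\kappa\circ L'\}.$$
This quantity satisfies the triangle inequality.

**Definition.** A system has *subpolynomial rank* if it has castles with heights $H_n\uparrow\infty$, with $K_n$ towers and label functions $L_n$, such that:

- **(R1)** $\log H_{n+1}/\log H_n\to1$ and $\log K_n/\log H_n\to0$;
- **(R2)** $\sum_n e(L_n\mid L_{n+1})<\infty$;
- **(R3)** $\mu\{L_n=*\}\to0$, and $e(1_E\mid L_n)\to0$ for every measurable set $E$.

**Theorem B.** *The conclusion of Theorem A holds for every system of subpolynomial rank.*

Conditions (R2) and (R3) pass to subsequences. After each chosen castle, choose the first one of height at least $H_nK_n^2\exp((\log H_n)^{3/4})$. This preserves (R1), so we may assume, for some $c>0$, that
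$$H_{n+1}\ge K_n^2e^{cn^3}H_n,\qquad cn^4\le\log H_n\le e^{o(n)}.\tag{2.1}$$
Since each level has measure at most $1/H_n$, we also have
$$\mu\{L_{n+1}=*,\ L_n\ne *\}\le e(L_n\mid L_{n+1})+1/H_n.\tag{2.2}$$

We now deduce Theorem A from Theorem B. Case 4 is immediate, with $K_n=1$ and $e(L_n\mid L_{n+1})=0$.

### Subshifts

The following argument uses special words, as in [Fe], together with a counter along periodic stretches.

**Proposition 2.1.** *A subshift with $p(n)\le n^{1+o(1)}$ has subpolynomial rank for every nonatomic invariant measure.*

*Proof.* By recurrence, almost no point is eventually periodic in either direction. In each large dyadic interval choose an integer $S$ minimizing $p(S+1)-p(S)$. Call these integers admissible. For them, $p(S+1)-p(S)\le S^{o(1)}$.

A word of length $S$ is *special* if it has several right extensions. The special words have $S^{o(1)}$ one-letter right extensions in total.

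Call a word of length $S$ *periodic* if its least period is at most $S/3$. Put $u(x)=x_{-S+1}\cdots x_0$. Suppose that $u(x)$ and $u(T^jx)$ are periodic, with $0<j\le S/3$. By the Fine–Wilf theorem they have the same least period, and their union has that period. Thus the times at which $u$ is periodic form runs separated by more than $S/3$.

A *switch* is a word of length $S+1$ exactly one of whose two $S$-subwords is periodic. At most two switches begin within any $\lfloor S/3\rfloor$ consecutive positions. Each switch occurs at each of the first $\lfloor S/3\rfloor$ positions in some word of length $2S$. Hence there are at most $2p(2S)/\lfloor S/3\rfloor=S^{o(1)}$ switches.

Define the *state* $\sigma_S(x)$ to be $u(x)$ if this word is not periodic. If it is periodic with least period $\rho$, put $\sigma_S(x)=(u(x),c(x))$. Here $c(x)$ is the length of the longest $\rho$-periodic word ending at $x_0$, reduced modulo the number $\rho2^i\in(S/2,S]$.

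*Mark* the following states:

- nonperiodic words that end a switch or end a one-letter extension of a special word;
- pairs $(u,c)$ with $c\equiv S$.

In the second case $u$ equals the first word of its run, so it also ends a switch. The states have three properties.

(i) There are $S^{o(1)}$ marked states. Every state has measure at most $3/S$, because it cannot recur within $S/3$ steps.

(ii) Between consecutive marked times, each state determines the next, and the gap is at most $2p(S)$. Indeed, no switch occurs in between. Within a run, the counter produces a mark at least every $S$ steps. Outside runs the continuation is forced, so a repeated word would make $x$ eventually periodic.

(iii) If $S'>S$, then $\sigma_{S'}$ determines $\sigma_S$. Either the periodic stretch defining $c(x)$ begins inside the longer word, or the longer word has the same least period and its counter refines $c(x)$.

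Choose a nondecreasing function $m=m(S)=S^{o(1)}$ exceeding the number of marked states, $2p(S)/S$, and $\log^2S$. Put $H(S)=\lfloor S/m^2\rfloor$. Starting from the left, cut each orbit interval between consecutive marked times into blocks of length $H(S)$, and discard the remainder. Classify blocks by the preceding marked state and their position in the interval.

This gives a castle with $S^{o(1)}$ towers that misses measure at most $3/m$. Its label determines the states throughout the block. Conversely, the label of $x$ is determined by $\sigma_S(T^jx)$ for $|j|\le mS$.

Start with a large admissible $S_1$. Let $S_{n+1}$ be the least admissible integer with $H(S_{n+1})\ge m(S_n)^2S_n$. Then (R1) and (R3) hold. By (iii),
$$e(L_n\mid L_{n+1})=O(1/m(S_n))=O(n^{-2}).\qquad\square$$

This proves case 3. An ergodic interval exchange is generated by its coding by continuity intervals, which has linear complexity. This gives case 2, including irrational rotations.

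Odometers are also covered. On $\varprojlim\mathbb Z/N_j\mathbb Z$, with $N_0=1$, code a point $x\neq0$ by the parity of the largest $j$ such that $x\equiv0\pmod{N_j}$. This function generates: zero is the only point near which it is not almost everywhere constant, so no nonzero translation preserves it.

If $N_j\le n<N_{j+1}$, an orbit segment of length $n$ contains at most one multiple of $N_{j+1}$. Its code is determined by the position and symbol of that multiple or, if there is none, by the initial residue modulo $N_j$. Thus $p(n)\le3n$.

### Pure point spectrum

Let $T$ be ergodic with pure point spectrum. If all its eigenvalues are roots of unity, it is an odometer. Otherwise it has an irrational rotation factor. Lift the castles of that factor, normalized by (2.1).

Let $\chi_j:X\to\mathbb T=\mathbb R/\mathbb Z$ be generating eigenfunctions, written additively. Partition $\mathbb T$ into $(n!)^3$ equal arcs. Subdivide each base of the $n$th castle according to the arcs containing $\chi_1,\dots,\chi_n$. The number of towers is multiplied by at most $(n!)^{3n}=H_n^{o(1)}$, so (R1) holds.

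On the castle, the new label $L'_n(x)$ determines $\chi_j(T^ix)$ to within $(n!)^{-3}$, for every $i$ and every $j\le n$. This gives (R3).

Consider the points for which some $\chi_j$, $j\le n$, evaluated at the base of their $n$th tower, lies within $((n+1)!)^{-3}$ of an arc endpoint. Averaging over rotations of the $n$th partition, we can make their measure at most $2n/(n+1)^3$. Together with (2.2), this gives
$$e(L'_n\mid L'_{n+1})\le2e(L_n\mid L_{n+1})+O(n^{-2}).$$
So (R2) holds, and case 1 follows.

The rest of the paper proves Theorem B.

## 3. Building blocks

Put $k=\dim M-1\ge2$, $Q=(0,1)^k$, and $Q_\lambda=[\lambda,1-\lambda]^k$. We work in $\overline Q\times\mathbb R$, with coordinates $(x,z)$ and $z$ vertical. Contraction with $dz\wedge dx_1\wedge\dots\wedge dx_k$ identifies divergence-free fields with closed $k$-forms. *Flat* means vanishing to infinite order.

### 3.1 A flat profile

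Let $Y^{-1}:\mathbb R\to(0,1)$ be the distribution function of the Cauchy law convolved with a symmetric probability measure. Its density has bounded derivatives and lies between $c/(1+y^2)$ and $1/\pi$. Hence $Y'\ge\pi$ and $|Y^{(r)}|\le C_r(1+|Y|)^{C_r}$.

Set $\Psi=1/(1+e^{-Y})$ on $(0,1)$. Extend it by $0$ on the left and $1$ on the right. Then $\Psi$ is smooth and $\Psi(1-x)=1-\Psi(x)$. With $\Psi_*=\min(\Psi,1-\Psi)$, we have on $(0,1)$, for $r\ge1$,
$$\Psi'\ge\Psi_*,\qquad|\Psi^{(r)}|\le C_r\Psi_*\log^{C_r}(1/\Psi_*),\qquad\min(x,1-x)\ge\frac c{\log(1/\Psi_*(x))}.\tag{3.1}$$

By giving the symmetric measure heavy tails, we can make $\Psi$ vanish at $0$ as fast as we wish. The required speed, specified in §4.4, depends only on $(M,\nu)$. Constants may depend on $\Psi$.

### 3.2 Lanes, tiles and moves

A *lane* is a horizontal box $(a,a+w)\times(0,1)^{k-1}$ with a flux $\phi>0$ and a direction, up or down. Its coordinate $\eta\in Q$ is
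$$\eta_1=\Psi\big((x_1-a)/w\big),\qquad\eta_j=\Psi(x_j)\quad(j\ge2),$$
with $\eta_1$ replaced by $1-\eta_1$ for a down lane. The form $\phi\,d\eta_1\wedge\dots\wedge d\eta_k$ defines a vertical field in the given direction.

A *channel* is a smooth family of orbit segments, parametrized by a first integral $\eta\in Q$, on which volume equals $\phi\,d\eta\,dt$. If the segments have duration $\tau(\eta)$, we call $\theta=\phi\tau$ the *mass density*. It is the density of the image of volume under $\eta$.

Our first four model *tiles* are unit cubes carrying the form
$$d\xi(x_1,z)\wedge d\Psi(x_2)\wedge\dots\wedge d\Psi(x_k).$$
With $\chi=\Psi(z)$, they are:

| Tile | $\xi$ | Effect |
|---|---|---|
| straight | $\Psi(x_1)$ | continues a lane |
| split | $(1-\chi)\Psi(x_1)+\frac\chi2\big(\Psi(2x_1)+\Psi(2x_1-1)\big)$ | makes two channels, with $\eta_1=2\xi$ and $\eta_1=2\xi-1$ |
| cap | $(1-\chi)\big(\Psi(2x_1)-\Psi(2x_1-1)\big)$ | feeds an up lane into a down lane |
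| spread | $(1-\chi)\Psi(3x_1)+\chi\Psi(x_1)$ | triples the width of a lane |

Except in the split tile, $\eta_1=\xi$. We need two more kinds.

A *shift* moves the endpoints of a lane by linear interpolation with weight $\Psi(z)$. Its mass density is its volume times that of the straight tile.

A *turn* starts with the form of one lane, or of two equally wide lanes, filling $Q$. Pull this form back by the rotation through angle $\alpha\Psi(z)$ in the coordinates $(\cot\pi x_1,\cot\pi x_j)$, where $\alpha\in\{\pm\pi/2,\pi\}$. In cotangent coordinates, flatness at the boundary means Schwartz decay, which rotations preserve. The resulting form is therefore smooth on the closed cube. Its effect is a quarter-turn or half-turn of the cross-section.

Tiles may be rescaled in $x_1$ and $z$, turned upside down, and multiplied by a signed flux. Each field is flat on the lateral faces. On the horizontal faces it agrees to infinite order with the lane fields, or with zero where there is no lane. Thus matching tiles glue smoothly. Each tile is filled by its channels up to a null set.

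A *layer* is a horizontal slab filled with tiles. Using shifts to equalize widths, we can perform each of the following moves in a bounded number of layers.

- **Halve** a lane in direction $\eta_j$: turn, split, and turn both halves back.
- **Exchange** adjacent lanes, preserving their $\eta$ coordinates: give the pair a half-turn, then give each lane a half-turn.
- **Join** an up lane to an adjacent down lane of equal flux, preserving $\eta$: cap them and spread a neighbouring lane over the cap.
- **Create** a connected pair of new lanes: perform a join upside down.

With at most $N$ lanes, of flux at most $\phi$, and layers of height $\delta\le1$, the field has $C^r$ norm at most $C_r\phi(N/\delta)^{C_r}$.

Transit times are unbounded near the walls. The next lemma controls them.

**Lemma 3.1.** *For each channel in a tile of volume $v$, each multi-index $\alpha$, and $0<\lambda\le1/4$,*
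$$\int_{Q_\lambda}|\partial^\alpha\theta|\le C_\alpha\,v\,\lambda^{-|\alpha|}\log^{C_\alpha}(1/\lambda).$$

*Proof.* It suffices to treat the models. Write $\lesssim$ for an inequality up to a factor $C\log^C(1/\lambda)$. By (3.1), $|\Psi^{(r)}|\lesssim\Psi_*+\lambda$ for $r\ge1$.

Suppose $Z_j$ are fields on the channel, tangent to the horizontal faces, with $Z_j\eta_i=\delta_{ij}$. Put $\mathcal L_jJ=\operatorname{div}(JZ_j)$. Integration by parts shows that $\partial^\alpha\theta\,d\eta$ is the image under $\eta$ of $(\mathcal L^\alpha1)\,dx\,dz$. It is therefore enough to show that, on $\{\eta\in Q_\lambda\}$, the $Z_j$ and their derivatives occurring in $\mathcal L^\alpha1$ are $\lesssim1/\lambda$.

For $j\ge2$ take $Z_j=\partial_{x_j}/\Psi'(x_j)$, and use (3.1).

For straight, split and spread tiles, write $x=x_1$ and take $Z_1$ to be a constant multiple of $\partial_x/\xi_x$. Only $x$-derivatives of $Z_1$ occur. Since $\xi_x$ is a sum of nonnegative terms, (3.1) gives $|\partial_x^r\xi|\lesssim\xi_x+\lambda$ for $r\ge1$. It remains to check that $\xi_x\ge c\lambda$.

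- For the straight tile this is (3.1).
- For the split tile, $\xi_x\ge\xi$ on $x\le1/4$, and $\xi_x\ge c(1/2-\xi)$ on $1/4\le x\le1/2$. The other half is symmetric.
- For the spread tile, $\xi_x\ge\xi$ on $x\le1/6$, and $\xi_x\ge c(1-\xi)$ elsewhere.

For the cap, write $\xi=\beta(x)\kappa(z)$ and take $Z_1=\nabla\xi/|\nabla\xi|^2$. This field is tangent to the bottom face. With $\beta_*=\min(\beta,1-\beta)$, and likewise $\kappa_*$,
$$|\nabla\xi|\ge c(\kappa\beta_*+\beta\kappa_*)\ge c\,\xi(1-\xi)\ge c'\lambda.$$
Also $|D^r\xi|\lesssim\kappa\beta_*+\beta\kappa_*+\lambda$ for $r\ge1$. These give the required bounds.

Finally, undoing the rotation converts a turn into straight lanes with a new volume density $J$. The derivatives of $J$ are bounded by negative powers of $\operatorname{dist}(x,\partial Q)$. By (3.1) they are $\lesssim1$ on $\{\eta\in Q_\lambda\}$. Apply the same argument to $\mathcal L^\alpha J$. $\square$

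**Lemma 3.2 (delays).** *Consider a layer of height $\delta\le1$ consisting of $N$ straight lanes of equal width and flux $\phi$. Let $0\le g_i\in C_c^\infty(Q)$. The layer can be replaced by one of height $\delta+\sum\int g_i$ in which the mass density of channel $i$ is increased by $g_i$. The lanes and the entry-to-exit maps are unchanged.*

*The new field is flat on the lateral faces. Its $C^r$ norm is at most $\phi$ times a polynomial in $N$, $1/\delta$ and $\max_i\|g_i\|_{C^{r+1}}$.*

*Proof.* On $\overline Q\times[0,1]$, keep the closed form of the straight lanes. Over lane $i$ use the volume density
$$\varrho=\delta+b(z)\,g_i(\eta)\,|\det D_x\eta|,$$
where $b\ge0$ is a bump function in $(0,1)$ of integral one. This gives the required mass densities.

Now apply the Knothe–Rosenblatt triangular map. It replaces $z$ by $\int_0^z\int_Q\varrho$, and replaces $x_j$ by its conditional distribution function given $z,x_1,\dots,x_{j-1}$. This diffeomorphism of closed boxes sends $\varrho$ to Lebesgue measure and leaves $x$ unchanged near the horizontal faces. The bounds follow by differentiation, using $\varrho\ge\delta$. $\square$

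## 4. Construction of the flow

Assume (R1)–(R3) and (2.1). Choose a power $\phi_n$ of $2^{-k}$ and a power $\epsilon_n$ of $1/2$ with
$$\phi_n\asymp(H_nH_{n+1})^{-1/2},\qquad\epsilon_n\asymp n^{-2}.$$
Put
$$q_n=(\phi_n/\phi_{n+1})^{1/k},\qquad\widehat H_n=\lfloor(1-n^{-2})H_n\rfloor,$$
$$\Delta_n=2^{-n}H_n\phi_{n+1},\qquad e_n=n^{-2}+e(L_n\mid L_{n+1}).$$
Then $\sum e_n<\infty$, and (2.1) gives
$$K_nH_n\phi_n+\frac1{H_{n+1}\phi_n}+\frac1{q_n}=O(e^{-cn^3}).\tag{4.1}$$

Call a sequence *moderate* if it is at most $H_n^{o(1)}$. The sequences $q_n$, $1/(H_n\phi_n)$, $1/\Delta_n$ and $n^{Cn}$ are moderate.

The construction starts at a large index $n_0$. The constants in §§4.1–4.3 do not depend on $n_0$.

### 4.1 Slots

Let $\kappa$ attain $e(L_n\mid L_{n+1})$. In each base $B_{w'}$ of castle $n+1$, choose a point $x_{w'}$ whose column has at most the average number of disagreements between $L_n$ and $\kappa\circ L_{n+1}$.

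For a tower $w$ of castle $n$, a *slot of type $w$* is a pair $(w',p)$ with
$$T^px_{w'}\in B_w,\qquad H_n\le p\le\widehat H_{n+1}-H_n.$$
Slots in the same tower are at least $H_n$ apart. For each slot set $\kappa_n(w',p+i)=(w,i)$, $0\le i<H_n$. Set $\kappa_n=*$ on all other labels.

The choice of $x_{w'}$ and (2.2) give
$$\mu\{L_n\ne\kappa_n\circ L_{n+1}\}=O(e_n).\tag{4.2}$$
Comparing the distributions of these two functions, we obtain
$$\sum_wH_n\Big|\mu(B_w)-\sum_{(w',p)\text{ of type }w}\mu(B_{w'})\Big|=O(e_n).\tag{4.3}$$

### 4.2 The inductive data

At stage $n$ we have a stack of layers $W_n=\overline Q\times[0,z_n]$. Its top face is divided into equally wide lanes of flux $\phi_n$. Up to a null set, $W_n$ is a disjoint union of *tubes*. These are channels that start at a down lane of the top face and end at an up lane, with the same lane coordinate at both ends.

Let $\eta_n$ be this coordinate, and let $t_n$ be the time since entry. The *core* of a tube is its part with $\eta_n\in Q_{\epsilon_n}$.

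One tube is called the *scrap tube*. The others are labelled by towers of castle $n$. We require, for some $\gamma_n\in[0,6]$:

- exactly $\lfloor\gamma_n\mu(B_w)/\phi_n\rfloor$ tubes have label $w$;
- each labelled tube has duration exactly $\widehat H_n$ throughout its core.

Initially, $W_{n_0}$ is an upside-down cap of height one. It forms the scrap tube, and $\gamma_{n_0}=0$.

Let $a_n$ be the volume of the scrap core. Let $b_n\ge a_n$ be the volume of $W_n$ outside the labelled cores. Let $D_{n,r}$ be the sum of the $C^r$ norms of all delays used in $W_n$. We will maintain
$$b_{m+1}\le b_m-a_m+Ce_m\quad(n_0\le m<n),\qquad D_{n,r}\le n^{C_rn}.\tag{4.4}$$
We regard a delay layer as its original straight tiles together with the delays. The total volume of all tiles will then be at most $1+\sum\Delta_n\le2$.

We first record an estimate valid at every stage. A tube passes through a channel of a tile along a box $\iota(Q)\subset Q$, with $\iota$ affine. That pass contributes $|\iota(Q)|\,\theta\circ\iota$ to the tube's mass density.

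Lanes will always be halved in the directions $1,\dots,k$ cyclically. Therefore, for a given channel, the boxes are disjoint and their sides lie in $[\lambda,2\lambda]$ for some $\lambda\ge\phi_n$. By the Sobolev inequality, the $C^r(Q_{\epsilon_n/2})$ norms of the contributions sum to at most
$$C_r\sum_{|\alpha|\le r+k+1}\lambda^{|\alpha|}\int_{Q_{\lambda\epsilon_n/2}}|\partial^\alpha\theta|.$$
By Lemma 3.1, tiles of total volume $v$ thus contribute total norm at most
$$vP_{n,r},\qquad\text{where }P_{n,r}=C_r(n\log H_n)^{C_r}=e^{o(n)}.\tag{4.5}$$
The delays contribute total $C^r$ norm at most $D_{n,r}$. In particular, the mass density of the scrap tube has $C^1$ norm at most $n^{Cn}$ on its core.

### 4.3 The inductive step

Cut every tube into $q_n^k$ *cells*, using the regular grid in $\eta_n$. Each cell has flux $\phi_{n+1}$ and coordinate $\eta_{n+1}=q_n\eta_n\bmod1$. Each core is a union of cells.

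We arrange all cells into ordered strings, possibly empty. Each string will become a new tube.

**Step 1: inherited tubes.** For each $w'$, prepare
$$m_{w'}=\lfloor\gamma_n\mu(B_{w'})/\phi_{n+1}\rfloor$$
strings labelled $w'$. To *serve* a slot $(w',p)$ of type $w$, take $m_{w'}$ unused core cells from a **single** tube labelled $w$. Put one in each of these strings, at position $p$. Serve slots, each at most once, for as long as possible.

The unused cells of labelled cores have total volume $O(e_n)$. To see this, first consider the types all of whose slots are served. By (4.3), they leave volume at most $O(e_n)+K_{n+1}H_{n+1}\phi_{n+1}$, where the last term accounts for rounding.

For any other type, each tube has fewer than $6/(H_{n+1}\phi_{n+1})$ unused core cells. These types leave total volume at most $36/(H_{n+1}\phi_n)$. Now apply (4.1).

**Step 2: fresh tubes.** The remaining core cells, including those of the scrap tube, have volume $v_n\le a_n+O(e_n)$. Set
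$$\gamma_{n+1}=\gamma_n+5v_n+n^{-2}.$$
Since $b_{n_0}=1$, (4.4) gives $\sum_{m\le n}a_m\le1+C\sum_{m\ge n_0}e_m$. Hence $\gamma_{n+1}\le6$ if $n_0$ is large.

Define the *length* of a remaining core cell to be its maximal duration. By the $C^1$ bound on the scrap core and (4.1), each length is at most
$$\max(H_n,n^{Cn}/\phi_n)\le H_{n+1}/4.$$
The same bound shows that the lengths sum to at most $(v_n+n^{Cn}/q_n)/\phi_{n+1}$.

Greedy packing therefore puts these cells into at most
$$1+\frac{4v_n+o(n^{-2})}{H_{n+1}\phi_{n+1}}$$
strings, each of total length at most $H_{n+1}/2$. The number of labelled tubes still required at stage $n+1$ is at least
$$\frac{(5v_n+n^{-2})\,\mu\{L_{n+1}\ne*\}}{H_{n+1}\phi_{n+1}}-K_{n+1}.$$
This is larger, by (R3) and (4.1). Add empty strings to reach the required number, and assign the missing labels arbitrarily.

**Step 3: scrap.** Put all cells outside the old cores into one string. It will be the new scrap tube.

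**Step 4: connections.** Add layers above $W_n$ that do the following, in order:

1. Halve the lanes cyclically until they correspond to cells.
2. Create a pair of lanes for each empty string.
3. Continue all lanes through a straight layer, reserved for delays.
4. Use exchanges and joins to connect the exit of each cell to the entry of the next cell in its string.
5. Finish with a straight layer.

Both straight layers have equally wide lanes. The numbers of lanes and layers are moderate. Give all these layers equal height, with total height $\Delta_n$.

By (4.5), an orbit with $\eta_{n+1}\in Q_{\epsilon_{n+1}/2}$ spends time at most
$$\Delta_nP_{n+1,0}/\phi_{n+1}<H_n/n^2\tag{4.6}$$
in the new tiles while traversing its tube.

**Step 5: exact timing.** Choose a cutoff $0\le\chi\le1$, supported in $Q_{\epsilon_{n+1}/2}$ and equal to one on $Q_{\epsilon_{n+1}}$, with $\|\chi\|_{C^r}=O(n^{2r})$.

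Suppose an inherited tube has cells at positions $p_1<\dots<p_m$. Each cell has duration $\widehat H_n$. We want its $m+1$ connecting pieces to have durations
$$p_1,\qquad p_{i+1}-p_i-\widehat H_n\quad(1\le i<m),\qquad\widehat H_{n+1}-p_m-\widehat H_n.$$
If $m=0$, we want the single duration $\widehat H_{n+1}$. All these numbers are at least $H_n/n^2$.

Each connecting piece crosses the reserved layer. At one such crossing, use Lemma 3.2 with
$$g=\phi_{n+1}\,\chi\cdot(\text{desired duration}-\text{present duration}).$$
This function is nonnegative by (4.6).

For a fresh tube, use the same formula once for the whole tube, with desired duration $\widehat H_{n+1}$. Again $g\ge0$, by Step 2 and (4.6). Every labelled core now has the required duration.

**Step 6: verification of (4.4).** The old cells in the new scrap tube have volume $b_n-a_n$. In a new labelled tube, the time due to old cells and new delays is everywhere at most $\widehat H_{n+1}$. Hence
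$$b_{n+1}\le b_n-a_n+12k\epsilon_{n+1}+\Delta_n.$$
The formula for the delays and (4.5) give
$$D_{n+1,r}\le C_rn^{2r}(1+P_{n+1,r}+D_{n,r}).$$
Starting from $D_{n_0,r}=0$, this yields the second bound in (4.4). Only the estimates with $r\le1$ were used to choose $n_0$. The induction is complete.

### 4.4 The limit flow on $M$

Let $\Omega_n$ be the union of the labelled cores, and put $\gamma=\lim\gamma_n$. Then $|\Omega_n|\to\gamma$, and $|W_n|=|\Omega_n|+b_n$ is bounded.

On any fixed $W_m$, the distribution of $\eta_m$ is absolutely continuous. Also $\eta_{n+1}=q_n\eta_n\bmod1$ for $n\ge m$. By Borel–Cantelli, almost every point lies in a core at all large stages. Every core cell is placed in a labelled tube, so almost every point lies in $\Omega_n$ for all large $n$.

Consequently $z_n\to\gamma\in[1,6]$. We have constructed a smooth divergence-free field $V$ on $\overline Q\times[0,\gamma)$.

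On $W_{n+1}\setminus W_n$, every $C^r$ norm of $V$ is at most $\phi_n$ times a moderate quantity. This follows from §3.2 and (4.4). Flatness and Taylor's formula then give, for all fixed $r$ and $m$,
$$|D^rV|\le H_n^{-1+o(1)}\operatorname{dist}(x,\partial Q)^m.\tag{4.7}$$
On the same region, $\gamma-z\ge\Delta_{n+1}=H_n^{-o(1)}$.

Let $\vartheta:Q\to S^k$ be spherical coordinates, with each angle reparametrized so that the Jacobian is constant. The map
$$(x,z)\longmapsto(1-z/\gamma)^{1/(k+1)}\vartheta(x)$$
sends the open box onto a full-measure subset of the open unit ball, preserving normalized volume. Its derivatives, and those of its inverse, are bounded by negative powers of $\operatorname{dist}(x,\partial Q)$ and $\gamma-z$.

By (4.7), all derivatives of the transported field tend to zero at the omitted points of the open ball, including the centre. The field therefore extends smoothly by zero to the open ball.

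We now use a result of Katok [Ka, Proposition 1.2]: *there is a diffeomorphism from the open unit ball onto a full-measure open subset of $M$ that sends normalized Lebesgue measure to $\nu$.* Fix it before choosing $\Psi$.

The boundary sphere corresponds to $z=0$. Near it,
$$V=\Psi(z)V_1(x)+\Psi'(z)V_2(x),$$
with $V_1,V_2$ flat on $\partial Q$. By (3.1), the derivatives of order at most $r$ of the field on $M$ are bounded there by $C\Lambda_r(z)\Psi(z)^{1/2}$. The function $\Lambda_r$ is locally bounded for $z>0$. It depends only on $r$ and Katok's map, and can be taken uniform in $\gamma\in[1,6]$.

Choose $\Psi$ at the outset so that $\Lambda_r(z)\Psi(z)^{1/2}\to0$ as $z\to0$, for every $r$. Extension by zero then gives a smooth $\nu$-preserving vector field on $M$.

Let $F$ be its time-one map. From now on we identify the open box with its image in $M$.

## 5. The factor and the phase

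On the core of a stage-$n$ tube labelled $w$, put $\widetilde L_n=(w,\lfloor t_n\rfloor)$. Put $\widetilde L_n=*$ off $\Omega_n$. The tube counts and (4.1) show that the total variation distance between the laws of $\widetilde L_n$ and $L_n$ tends to zero.

Let $\Omega'_n\subset\Omega_n\cap\Omega_{n+1}$ consist of the points in cells that served a slot. By Step 1, $\nu(\Omega_n\setminus\Omega'_n)=O(e_n)$. Therefore the sets
$$E_n=\bigcap_{m\ge n}\Omega'_m$$
increase to a set of full measure. On the part of $\Omega'_n$ in a cell placed at position $p$,
$$t_{n+1}=t_n+p,\qquad d\eta_{n+1}=q_n\,d\eta_n,\qquad\widetilde L_n=\kappa_n\circ\widetilde L_{n+1}.\tag{5.1}$$

It follows that the formulas
$$s=t_n\bmod1,\qquad\mathbf g=\phi_n^{2/k}|d\eta_n|^2+dt_n^2\qquad\text{on }E_n$$
consistently define a *phase* $s:M\to\mathbb T$ and a measurable Riemannian metric $\mathbf g$. In tube coordinates $F$ is translation by one in $t_n$, except in the last unit of time. Thus $F$ preserves $\mathbf g$.

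**Proposition 5.1.** *There is a factor map $\Pi:(M,\nu,F)\to(X,\mu,T)$ with*
$$\nu\{\widetilde L_n\ne L_n\circ\Pi\}\to0.$$
*On $E_n$, the coordinate $\eta_n$ agrees almost everywhere with a measurable function of $\Pi$. The pair $(\Pi,s)$ generates the measurable sets of $M$.*

*Proof.* By (4.2) and (5.1), the same map $\kappa_n\circ\dots\circ\kappa_{m-1}$ recovers the $n$th label from the $m$th in both spaces. The error tends to zero with $n$, uniformly in $m>n$. Hence the joint laws of $(L_n,L_m)$ and $(\widetilde L_n,\widetilde L_m)$ are $o(1)$-close in total variation, uniformly in $m>n$.

Identify $X$ with $[0,1]$. By (R3), choose functions $\psi_n$ with $\psi_n\circ L_n\to\mathrm{id}$ in measure. Then $\psi_n\circ\widetilde L_n$ is Cauchy in measure. Its limit $\Pi$ has law $\mu$.

Letting $m\to\infty$ shows that the laws of $(\widetilde L_n,\Pi)$ and $(L_n,\mathrm{id})$ are $o(1)$-close in total variation. This proves the displayed assertion. Both $F$ and $T$ raise the level by one outside sets of measure $o(1)$, so $\Pi\circ F=T\circ\Pi$.

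On $\Omega'_m$, the label $\widetilde L_{m+1}$ determines the slot. Each slot was served from a single tube, so this label determines the stage-$m$ tube and $\lfloor t_m\rfloor$. These in turn determine the cells at the preceding stages.

Thus on $E_n$, for $m>n$, the label $\widetilde L_{m+1}$ determines the stage-$n$ tube and $\lfloor t_n\rfloor$. It also determines $\eta_n$ to within $1/(q_n\cdots q_{m-1})$. Letting $m\to\infty$, all three are functions of $\Pi$ on $E_n$. Together with $s$ they determine the point. Since the $E_n$ increase to full measure, $(\Pi,s)$ is injective off a null set. $\square$

## 6. Moving the phase into the cross-section

We next construct a diffeomorphism of a long tube that records the phase in the transverse coordinate and almost commutes with the time-one map. Write $U(\eta,t)=(\eta,t+1)$.

**Lemma 6.1.** *Given $\varepsilon>0$ and $r\geq1$, there are $\lambda,c,C>0$ with the following property. For every large integer $\ell$ and every integer $H\ge3\ell$, there are a volume-preserving diffeomorphism $h$ of $Q\times\mathbb R$, supported in $Q_\lambda\times[\ell/20,H-\ell/20]$, and a Borel map $\sigma:Q\to\mathbb T$, such that:*

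*(i) The maps $h^{-1}Uh$ and $U$ agree for $0.9\ell\le t\le H-0.9\ell$. In the coordinates $(\eta,t/\ell)$ they are everywhere $C\ell^{-c}$-close in $C^r$.*

*(ii) For each integer $i\in[\ell,H-\ell)$, outside a subset of $Q\times[i,i+1)$ of measure at most $\varepsilon$, the image $(\eta',t')=h(\eta,t)$ satisfies*
$$\lfloor t'\rfloor=i,\qquad\operatorname{dist}_{\mathbb T}(\sigma(\eta'),t)<\varepsilon,\qquad Dh=\mathrm{Id}.$$

*Proof.* We first use the cross-section $\mathbb T\times(0,1)^{k-1}$, with coordinates $b=(a,u,v)$, where $v\in(0,1)^{k-2}$. Identify $Q$ with the complement of $\{a=0\}$. Let $R_\beta$ rotate $a$ by $\beta$. Braces denote fractional parts.

**An exact model.** Perform the following three maps in succession:
$$t\mapsto t+u-\tfrac12,\qquad u\mapsto\{u+a-t-\tfrac12\},\qquad t\mapsto t+\tfrac12-\{a-u\}.$$
Each preserves volume and commutes with $U$. Their composition is
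$$(a,u,v,t)\longmapsto(a,\{a-t\},v,\lfloor t\rfloor+u).\tag{6.1}$$
It preserves $\lfloor t\rfloor$, and the old phase is the new value of $a-u$.

The first and third maps are shears by functions of mean zero. The second is $(b,t)\mapsto(R_tg^0R_{-t}b,t)$, where
$$g^0(a,u,v)=(a,\{u+a-\tfrac12\},v).$$

**Smoothing.** Approximate the two shear functions in measure by mean-zero functions in $C_c^\infty(Q)$ that are locally constant outside a small set.

Approximate $g^0$ in measure by the endpoint of a compactly supported volume-preserving isotopy $(g_y)_{0\le y\le1}$ of $Q$. We take $g_0=\mathrm{id}$, and $g_1$ locally a translation outside a small set. This is the standard approximation of [AK, GKa]. One first approximates by a permutation of small cubes. A transposition of adjacent cubes is then obtained from cut-off half-turns of their union and of each cube.

We obtain three smooth maps commuting with $U$. Their composition is as close in measure to (6.1) as we wish, and has identity derivative outside a small set. Fix these maps.

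Lift them through the covering $a\mapsto qa$, and call the lifts $A_1,A_2,A_3$. The maps $A_1,A_3$ are shears, and
$$A_2(b,t)=(R_{t/q}\,g_1^q\,R_{-t/q}b,t).$$
The lifted isotopy $g_y^q$ commutes with $R_{1/q}$. All derivatives of the lifted data grow at most polynomially in $q$. For every $q$, the composition $A_3A_2A_1$ satisfies (ii), with $\sigma=qa-u$ and with error at most $\varepsilon/2$.

**Cutting off.** Put $\zeta=t/\ell$. Choose plateau functions $\chi_3,\chi_2,\chi_1$ of $t$ that rise from zero to one on
$$[0.1\ell,0.2\ell],\qquad[0.4\ell,0.5\ell],\qquad[0.7\ell,0.8\ell],$$
respectively, and fall symmetrically near $H$. Their $\zeta$-derivatives are bounded uniformly in $\ell$ and $H$.

For $i=1,3$, let $\varphi_i$ be the shear function of $A_i$. It has mean zero, so $\varphi_i=\operatorname{div}\Xi_i$ for a compactly supported field $\Xi_i$, obtained by lifting a fixed field. Let $h_i$ be the time-one map of the divergence-free field
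$$\chi_i(t)\varphi_i(b)\,\partial_t-\chi_i'(t)\,\Xi_i(b).$$
It equals $A_i$ on the plateau, except within a bounded distance of its ends. In the coordinates $(b,\zeta)$ it is $O(q^C/\ell)$-close to the identity in $C^{r+1}$.

The map $A_2$ oscillates rapidly in $\zeta$, so we cut it off in a rotating frame. Choose a cube $J\Subset(0,1)^{k-1}$ such that $\mathbb T\times J$ contains the support of the isotopy. Choose $\psi\in C_c^\infty((0,1)^{k-1})$ equal to one on $J$, and put
$$\widetilde R_\beta(a,u,v)=(a+\beta\psi(u,v),u,v).$$

Near the lower end, let $\beta(t)$ be $t/q$ times a bump function of $\zeta$ supported in $[0.3,0.6]$ and equal to one near $[0.4,0.5]$. Near the upper end, use the reflected bump times $(t-q\lfloor H/q\rfloor)/q$. Set $\beta=0$ elsewhere.

Then $\beta(t)\equiv t/q\pmod1$ near both transitions of $\chi_2$. For $q\le\ell$, the difference $\beta(t+1)-\beta(t)$ is $O(1/q)$ in $C^r$, as a function of $\zeta$. Define
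$$h_2(b,t)=\big(R_{t/q}\,g^q_{\chi_2(t)}\,R_{-t/q}\,\widetilde R_{\beta(t)}b,\ t\big).$$

Away from the transitions of $\chi_2$, and also when $(u,v)\notin J$, the transverse component of $h_2^{-1}Uh_2$ is $\widetilde R_{\beta(t)-\beta(t+1)}$. In the remaining region it is
$$R_{-1/q}\,\big(g^q_{\chi_2(t+1)}\big)^{-1}g^q_{\chi_2(t)}.$$
Both expressions are $O(1/q+q^C/\ell)$-close to the identity in $C^r$, in the variables $(b,\zeta)$.

Put $h=h_3h_2h_1$. In the region where $h_i$ is being cut off, the factors to its left commute with $U$, and those to its right are the identity. So $h^{-1}Uh=h_i^{-1}Uh_i$ there. Taking $q=\lfloor\ell^{1/(C+1)}\rfloor$ proves (i). In the middle of the tube $h=A_3A_2A_1$, which gives (ii).

**Returning to $Q$.** For small $\rho$, independent of $\ell$ and $H$, all transverse supports lie in the interior of $\mathbb T\times[\rho,1-\rho]^{k-1}$. This set has a volume-preserving embedding into $Q$ that is the identity on $Q_\rho$.

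To construct it, work in the $(a,u)$-plane. Join the right side of $[\rho,1-\rho]^2$ to its left side by a band of area $2\rho(1-2\rho)$ in the surrounding frame. Make the parametrization of the band area-preserving with the triangular map used in Lemma 3.2.

Conjugate $h$ by this fixed embedding and extend by the identity. Property (i) is preserved. The exceptional set in (ii) grows by $O(\rho)$, which is less than $\varepsilon/2$ for small $\rho$. $\square$

**Proposition 6.2.** *There are $h_j\in\mathrm{Diff}^\infty(M,\nu)$ such that:*

1. *$h_j^{-1}Fh_j\to F$ in $C^\infty$;*
2. *$h_j^{-1}Fh_j=F$ and $h_j^*\mathbf g=\mathbf g$ outside sets of measure tending to zero;*
3. *$\Pi\circ h_j\to\Pi$ in measure;*
4. *for every $\psi\in L^1(\nu)$, the $L^1$ distance from $\psi$ to the functions of $\Pi\circ h_j$ tends to zero.*

*Proof.* Fix $\varepsilon$ and $r$, and take $\lambda$ from Lemma 6.1. For large $n$, we have $Q_\lambda\subset Q_{\epsilon_n}$.

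Both ends of every stage-$n$ tube cross the final straight layer of $W_n$. The reciprocals of its height and lane width are moderate, and its flux is $H_n^{-1+o(1)}$. Let $\ell_n$ be the integer part of the minimal crossing time over $Q_\lambda$. Then
$$\ell_n=H_n^{1-o(1)},\qquad\ell_n=O(\Delta_{n-1}/\phi_n)=o(H_n).$$

Consider the first and last $\ell_n$ units of time, with $\eta_n\in Q_\lambda$. By the explicit straight-lane formula, the chart $(\eta_n,t_n/\ell_n)$ and its inverse have moderate derivatives of each order there. This remains true in $M$. Indeed, these regions lie at distance at least $H_n^{-o(1)}$ from the lateral and top faces of the box, and Katok's map is a fixed diffeomorphism near the centre of the ball.

Apply Lemma 6.1 in every labelled tube, with $H=\widehat H_n$ and $\ell=\ell_n$. Extend by the identity to obtain $h\in\mathrm{Diff}^\infty(M,\nu)$. Then
$$d_{C^r}(h^{-1}Fh,F)\le H_n^{o(1)}\ell_n^{-c}\longrightarrow0.$$
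The two maps differ only on a set of measure $O(\ell_n/H_n)$.

Outside a set of measure at most $\varepsilon+o(1)$, a point and its $h$-image both lie in $E_n$, and
$$\widetilde L_n\circ h=\widetilde L_n,\qquad h^*\mathbf g=\mathbf g,\qquad\operatorname{dist}_{\mathbb T}(\sigma\circ\eta_n\circ h,s)<\varepsilon.$$

Take $\varepsilon=1/j$, $r=j$, and $n=n_j$ sufficiently large. Assertions 1 and 2 follow. Proposition 5.1 and (R3) give assertion 3.

Proposition 5.1 also shows that $s$ is a limit in measure of functions of $\Pi\circ h_j$. Continuous functions of $(\Pi,s)$ are dense in $L^1(\nu)$, so assertion 4 follows. $\square$

## 7. Proof of Theorem B

Recall that $X=[0,1]$. Fix a dense sequence $(\psi_i)$ in $L^1(\nu)$ and a complete metric $d_\infty$ on $\mathrm{Diff}^\infty(M,\nu)$. Starting with $\Gamma_0=\mathrm{id}$, define
$$\Gamma_m=h_{j_m}\Gamma_{m-1},\qquad f_m=\Gamma_m^{-1}F\Gamma_m,\qquad\Pi_m=\Pi\circ\Gamma_m,\qquad\mathbf g_m=\Gamma_m^*\mathbf g.$$
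Then $\Pi_m\circ f_m=T\circ\Pi_m$ and $f_m^*\mathbf g_m=\mathbf g_m$.

By Proposition 6.2, we can choose $j_m$ so large that:

- $d_\infty(f_m,f_{m-1})<2^{-m}$ and $\|\Pi_m-\Pi_{m-1}\|_1<2^{-m}$;
- $f_m=f_{m-1}$ and $\mathbf g_m=\mathbf g_{m-1}$ outside a set of measure $2^{-m}$;
- there are continuous functions $u_{m,i}$ on $X$ with $\|\psi_i-u_{m,i}\circ\Pi_m\|_1<2^{-m}$ for $i\le m$;
- $\|u_{l,i}\circ\Pi_m-u_{l,i}\circ\Pi_{m-1}\|_1<2^{-m}$ for $i\le l<m$.

For the third condition, apply assertion 4 of that proposition to $\psi_i\circ\Gamma_{m-1}^{-1}$.

The maps $f_m$ converge to some $f\in\mathrm{Diff}^\infty(M,\nu)$. The maps $\Pi_m$ converge in measure to a measure-preserving map $\Pi_\infty$. Since all these maps preserve measure, Lusin's theorem allows passage to the limit in the intertwining identity:
$$\Pi_\infty\circ f=T\circ\Pi_\infty.$$
The last two conditions give
$$\|\psi_i-u_{m,i}\circ\Pi_\infty\|_1\le2^{1-m}\qquad(i\le m).$$
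Hence $\Pi_\infty$ generates all measurable sets of $M$. It is therefore an isomorphism from $(M,\nu,f)$ to $(X,\mu,T)$.

Finally, by Borel–Cantelli, $\mathbf g_m$ is eventually constant at almost every point. Its limit $\mathbf g_\infty$ is a measurable Riemannian metric. Likewise $f_m=f$ eventually at almost every point, and $Df_m=Df$ almost everywhere on $\{f_m=f\}$. The identities $f_m^*\mathbf g_m=\mathbf g_m$ therefore give $f^*\mathbf g_\infty=\mathbf g_\infty$ almost everywhere.

This proves Theorem B, and with it Theorem A. $\blacksquare$
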